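\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\DeclareMathOperator*{\Ex}{\mathbb{E}}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\poly}{poly}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Sift}{\textsc{Sift}}
\newcommand{\Split}{\textsc{Split}}
\newcommand{\Find}{\textsc{Find}}

\title{Hidden Erd\H{o}s--Hajnal Sets and Approximation Algorithms\\ for All Hereditary Subgraph Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fix a hereditary graph property $\Pi$, such as being perfect, chordal or planar. The Maximum $\Pi$-Subgraph problem asks for a largest induced subgraph with property $\Pi$. The published approximation algorithms beat the trivial ratio $n$ only by logarithmic factors: by $\log n$ for general $\Pi$, by about $\log^2 n$ if $\Pi$ excludes a clique or an independent set [Halld\'orsson; JGAA'00], and by about $\log^3 n$ in the special case of cliques [Feige; SIDMA'04].

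We give a randomized polynomial-time algorithm with ratio $n/2^{\Omega(\sqrt{\log n})}$ for \emph{every} nontrivial hereditary property, including those with infinitely many minimal forbidden subgraphs. The same ratio holds with vertex weights, and for partitioning a graph into few parts with property $\Pi$.

The result follows from an algorithmic Erd\H{o}s--Hajnal theorem for \emph{hidden} subgraphs. If some unknown $2^{-c\sqrt{\log n}}$-fraction of the vertices induces an $H$-free graph, then we can find a clique or an independent set of size $2^{c\sqrt{\log n}}$. Up to the constant $c$, this is the bound that Erd\H{o}s and Hajnal proved when the whole graph is $H$-free. The proof interleaves their recursion with density increments in the style of [Kelley, Meka; FOCS'23], carried out for a set that the algorithm never sees.
\end{abstract}

\section{Introduction}

A graph property $\Pi$ is \emph{hereditary} if it is closed under taking induced subgraphs. It is \emph{nontrivial} if it holds for infinitely many graphs and fails for at least one. In the \emph{Maximum $\Pi$-Subgraph} problem we are given an $n$-vertex graph and want a largest vertex set that induces a graph in $\Pi$. This one definition covers the search for large perfect, chordal, interval, comparability, planar and bipartite subgraphs, as well as for cliques and independent sets.

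The hardness results treat all these problems at once. Lewis and Yannakakis~\cite{LY80} proved that each is NP-hard, and Lund and Yannakakis~\cite{LY93} that each is hard to approximate. Feige and Kogan~\cite{FK05} ruled out the ratio $n^{1-\epsilon}$ under standard assumptions. The remaining question is how much can be saved over the ratio $n$, which a single vertex achieves.

So far the savings have been logarithmic. Halld\'orsson~\cite{Hal00} obtained the ratio $O(n/\log n)$ for general $\Pi$, and $O(n(\log\log n/\log n)^2)$ if $\Pi$ excludes some clique or some independent set. For Maximum Clique, Boppana and Halld\'orsson~\cite{BH92} saved a factor $\log^2 n$, and Feige~\cite{Fei04} saved $\log^3 n/(\log\log n)^2$. For the related Maximum Balanced Biclique problem, Manurangsi~\cite{Man26} recently saved about $\log^3 n$. We know of no published super-polylogarithmic saving for any nontrivial $\Pi$, and of no improvement on $n/\log n$ that holds for all $\Pi$.

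\paragraph{Main Result.}
We obtain a super-polylogarithmic saving for the whole family.

\begin{theorem}[Maximum $\Pi$-Subgraph]\label{thm:main}
For every nontrivial hereditary property $\Pi$ there is a randomized polynomial-time algorithm that approximates Maximum $\Pi$-Subgraph within a factor $n/2^{\Omega(\sqrt{\log n})}$, even with nonnegative vertex weights.
\end{theorem}

The algorithm never tests membership in $\Pi$, so $\Pi$ need not be decidable in polynomial time. As a bound for all $\Pi$, the ratio has the right form: Khot and Ponnuswami~\cite{KP06} showed that Maximum Clique has no $n/2^{(\log n)^{3/4+\gamma}}$-approximation for any $\gamma>0$, unless NP has randomized quasi-polynomial algorithms.

We get the same ratio for \emph{Minimum $\Pi$-Partition}, the problem of partitioning the vertices into as few sets as possible that each induce a graph in $\Pi$. Its special cases include vertex arboricity and the chromatic, cochromatic and subchromatic numbers.

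\begin{theorem}[Minimum $\Pi$-Partition]\label{thm:partition}
For every nontrivial hereditary property $\Pi$ there is a randomized polynomial-time algorithm that approximates Minimum $\Pi$-Partition within a factor $n/2^{\Omega(\sqrt{\log n})}$.
\end{theorem}

\paragraph{A Hidden Erd\H{o}s--Hajnal Theorem.}
A property such as chordality has minimal forbidden subgraphs of unbounded size. Its feasible sets are therefore not the independent sets of any hypergraph of bounded rank. What all nontrivial properties share is that they exclude \emph{some} graph $H$. Erd\H{o}s and Hajnal~\cite{EH89} proved that every $H$-free graph on $n$ vertices has a clique or an independent set of size $2^{\Omega(\sqrt{\log n})}$, and their proof is constructive. We cannot run it on the optimal solution, because we do not know where that solution is. Our main technical result says that this knowledge is not needed.

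\begin{theorem}[Hidden Erd\H{o}s--Hajnal]\label{thm:eh}
For every graph $H$ there are a constant $c>0$ and a randomized polynomial-time algorithm with the following guarantee. Let $G$ be a graph on $n$ vertices, with $n$ sufficiently large, and suppose that some set of at least $n/2^{c\sqrt{\log n}}$ vertices induces an $H$-free subgraph. Then with high probability the algorithm finds a clique or an independent set of size at least $2^{c\sqrt{\log n}}$. If $H$ is complete, the output is an independent set.
\end{theorem}

Nothing is assumed about the rest of $G$. In particular, the subgraph outside the hidden set may be random, with no clique or independent set of more than logarithmic size.

\subsection{On the Techniques}

The analytic core of the proof is due to Kelley and Meka~\cite{KM23}, and to Kelley, Lovett and Meka~\cite{KLM24} in the setting of matrices. Their observation is that the odd moments of a positive semidefinite kernel are nonnegative. Hence even a rare downward deviation forces an upward one, and the upward deviation yields a density increment. Abboud, Fischer, Kelley, Lovett and Meka~\cite{AFKLM24} gave this dichotomy an algorithmic form, which either certifies regularity or outputs a denser piece to recurse on. We use the same scheme, and keep the name \emph{sifting}. In their setting the object that becomes denser is the input matrix. In ours it is the unknown solution, so we can only output a list of candidates.

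Semidefinite relaxations were used to find independent sets in graphs with a linear-size independent set by Alon and Kahale~\cite{AK98}. Higher-order relaxations and conditioning appear in the work of Chlamt\'a\v{c} and Singh~\cite{CS08} and of Barak, Raghavendra and Steurer~\cite{BRS11}. Instead of solving a high level of a hierarchy, we let the rounding procedure generate the constraints that it needs. This follows the round-or-cut method~\cite{CFLP00} and the solvers of Guruswami and Sinop~\cite{GS12}, and we analyze it as a projected gradient method~\cite{Zin03}. The construction of a cograph from nearly pure pairs is that of Erd\H{o}s and Hajnal~\cite{EH89}; see Fox and Sudakov~\cite{FS08} for counting versions.

\section{Preliminaries}

Logarithms are to base $2$ and $[h]=\{1,\dots,h\}$. We write $x_+=\max(x,0)$ and $x_-=\max(-x,0)$. The property $\Pi$, the graph $H$ and its order $h$ are fixed, and all constants may depend on them.

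\subsection{Machine Model}
The algorithm has one numerical step: Euclidean projection onto an explicit bounded region defined by linear and semidefinite constraints. The ellipsoid method performs it in polynomial time, up to an error $2^{-\poly(n)}$ in the constraints and the objective~\cite{GLS88}. As is customary, we describe this step as exact. The error is harmless, since the estimates in Section~\ref{sec:sifting} hold with slack at least $n^{-O(1)}$ for the parameters that we use.

\subsection{Graphs and Densities}
A \emph{copy} of a graph $H$ on $[h]$ is a tuple $(v_1,\dots,v_h)$ of distinct vertices such that $v_i v_j$ is an edge exactly when $ij\in E(H)$. A vertex set is \emph{$H$-free} if it contains no copy. Adding vertices to $H$ preserves $H$-freeness. So we always assume that $h\ge2$ is a power of two, and we keep $H$ complete if it was complete.

For a set $S$ and a nonempty set $W$, the \emph{density} of $S$ in $W$ is
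\[
\dens_W(S)=\frac{|S\cap W|}{|W|}.
\]
A pair $(A,B)$ of disjoint vertex sets is \emph{$\eta$-sparse} if each vertex of $A$ has at most $\eta|B|$ neighbors in $B$. It is \emph{$\eta$-dense} if each vertex of $A$ has at most $\eta|B|$ non-neighbors in $B$. In both cases we call the pair \emph{$\eta$-pure}. The few neighbors of a vertex (in a sparse pair) or its few non-neighbors (in a dense pair) are its \emph{exceptional partners}.

A \emph{cograph} is built from single vertices by disjoint unions and complete joins. By induction over the construction, a cograph on $D$ vertices has a clique and an independent set whose sizes multiply to at least $D$, and both can be read off from the construction.

\subsection{Moment Tensors}\label{sec:tensors}
Let $U$ be a set of size $m$. For functions on $U^h$ we use the uniform measure, the inner product $\langle M,M'\rangle=\Ex[MM']$ and its norm $\|\cdot\|$. The \emph{marginals} of $M\colon U^h\to\mathbb R$ are
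\[
M_j(v_1,\dots,v_j)=\Ex_{v_{j+1},\dots,v_h\in U}M(v_1,\dots,v_h)\qquad(0\le j\le h).
\]
Given a family $\cF\subseteq U^h$ of forbidden tuples and $K\ge1$, let $\cK$ be the convex set of all $M$ such that:
\begin{enumerate}
\item $0\le M\le K^h$ and $M_0=1$.
\item $M$ vanishes on $\cF$.
\item For $j=1,2,4,\dots,h/2$, the $U^j\times U^j$ matrix $M_{2j}$ is symmetric and positive semidefinite.
\end{enumerate}
Call $S\subseteq U$ \emph{$\cF$-free} if $S^h\cap\cF=\emptyset$. If such a set has density at least $1/K$, and $\varphi=\one_S/\dens_U(S)$, then $\varphi^{\otimes h}\in\cK$. The marginals of this tensor are the tensors $\varphi^{\otimes j}$.

For parameters $\lambda>1$ and $\beta>0$, and for $j\in[h]$ and $i\ge1$, put
\[
\Omega_{j,i}(M)=\bigl\{(w,v)\in U^{j-1}\times U:\ M_j(w,v)>\lambda^{2i}\max(M_{j-1}(w),1)\bigr\}.
\]
We say that $M$ is \emph{spread} if $|\Omega_{j,i}(M)|\le\beta^i m^j$ for all $j$ and $i$. Informally, conditioning on a few vertices rarely makes another vertex much more likely.

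\section{Technical Overview}

Let $S$ be the hidden $H$-free set, of density $1/k$. We aim for an induced cograph on $D$ vertices. Think of $k$ and $D$ as being equal to $2^{c\sqrt{\log n}}$.

\paragraph{The Case of a Known Set.}
Suppose first that $S$ is the whole graph. A greedy attempt to embed $H$ must fail, and its failure exhibits an $\eta$-pure pair $(A,B)$ in which each side has a $\poly(\eta)$-fraction of the vertices. Take $\eta\ll1/D$. We recursively find a cograph in $A$, delete its exceptional partners from $B$, and recursively find a cograph in what remains of $B$. The union is again a cograph. There are $\log D$ levels and each loses a factor $\poly(D)$ in size, so $n\ge2^{O(\log^2D)}$ vertices suffice.

\paragraph{Our Sifting Theorem.}
When $S$ is hidden, the embedding may simply succeed outside $S$. The next theorem deals with this. It either finds that copies of $H$ are rare after all, or it moves closer to $S$.

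\begin{theorem}[Sifting]\label{thm:sift}
Let $h\ge2$ be a power of two. There are constants $\lambda\in(1,\frac32]$ and $C_0$, and a randomized algorithm $\Sift(U,\cF,\delta)$, for $\cF\subseteq U^h$ and $\delta\in(0,\frac12]$, that returns one of the following:
\begin{enumerate}
\item A set $U_0\subseteq U$ with $|U_0|\ge0.99|U|$ and $|\cF\cap U_0^h|\le\delta|U|^h$.
\item Lists $\cL_1,\cL_2,\dots$ of subsets of $U$, where $|\cL_i|\le\delta^{-C_0i}$ and every $W\in\cL_i$ has size at least $\delta^{C_0i}|U|$.
\end{enumerate}
Which case occurs depends only on the input. In Case~2, for every $\cF$-free set $S\subseteq U$ with $\dens_U(S)\ge\delta$, with probability at least $1-\delta$ there are $i\ge1$ and $W\in\cL_i$ such that $\dens_W(S)\ge\lambda^i\dens_U(S)$. The running time is $\poly(|U|,1/\delta)$.
\end{theorem}

The gain in density, the loss in size and the length of the list are all exponential in the same \emph{level} $i$. This is what lets us amortize. A density can grow by a factor of at most $k$, so the levels along a chain of increments add up to $O(\log k)$. The total loss in size and the total branching are then both $\delta^{-O(\log k)}$.

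\subsection{Sifting a Set That We Cannot See}
We maintain a tensor $M\in\cK$ as a guess for the true tensor $M^*=\varphi^{\otimes h}$. If $M$ is spread, the odd-moment argument shows that $M\ge\frac12$ on all but a $\delta$-fraction of the tuples in a large set $U_0$. Since $M$ vanishes on $\cF$, we are in Case~1.

If $M$ is not spread, it predicts that $S$ is unusually dense in certain explicit sets. We add a random sample of these sets to the lists. If the prediction is often right, the sample probably contains a density increment. If it is mostly wrong, we have a linear test that separates $M$ from $M^*$, and a gradient step brings $M$ closer to $M^*$. The algorithm cannot tell which of the two happened, and it does not have to. The distance to $M^*$ is bounded, so the prediction cannot be wrong in every step.

\subsection{Interleaving Increments and Pure Pairs}
It is tempting to sift until copies of $H$ have density $\delta$, and then to forget about $S$ and run the Erd\H{o}s--Hajnal recursion. That recursion needs $\delta\approx2^{-\log^2D}$ to survive all its levels. Sifting would then need $\log n\approx\log k\cdot\log^2D$, which gives only the exponent $\frac13$.

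Instead we keep $\delta=1/\poly(kD)$, which supports just one level of the recursion, and we sift again on both sides of the pure pair. For this to work, $S$ must stay dense in \emph{both} sides. We arrange this by partitioning almost all vertices into pure pairs with sides of equal size. If $S$ nearly misses one side of every pair, then it is noticeably denser on some other side, which is again an increment.

\begin{theorem}[Splitting]\label{thm:split}
For every graph $H$ there are constants $\lambda>1$ and $C\ge1$, and a randomized algorithm $\Split(U,\eta)$, for $\eta\in(0,\frac12]$ and a vertex set $U$ of size at least $\eta^{-C}$, that returns:
\begin{itemize}
\item A list $\cP$ of at most $\eta^{-C}$ $\eta$-pure pairs $(A,B)$ in $U$ with $|A|=|B|\ge\eta^C|U|$. If $H$ is complete, all of them are $\eta$-sparse.
\item Lists $\cL_1,\cL_2,\dots$ of subsets of $U$, where $|\cL_i|\le\eta^{-Ci}$ and every $W\in\cL_i$ has size at least $\eta^{Ci}|U|$.
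\end{itemize}
For every $H$-free set $S$ with $\alpha=\dens_U(S)\ge\eta$, with probability at least $1-\eta$ one of the following holds:
\begin{enumerate}
\item Some $(A,B)\in\cP$ has $\dens_A(S)\ge\alpha/4$ and $\dens_B(S)\ge\alpha/4$.
\item For some $i\ge1$, some $W\in\cL_i$ has $\dens_W(S)\ge\lambda^i\alpha$.
\end{enumerate}
The running time is $\poly(|U|)$.
\end{theorem}

Each level of the recursion now costs only a constant factor in density, which can be won back by a constant number of increments. Every path through the recursion therefore has total level $O(\log kD)$, and $n\ge2^{O(\log^2kD)}$ vertices suffice.

\subsection{Further Improvements?}
For general $H$, the best bound we know for cliques or independent sets in $H$-free graphs is $2^{\Omega(\sqrt{\log n\log\log n})}$, due to Buci\'c, Nguyen, Scott and Seymour~\cite{BNSS24}. Raising the exponent $\frac12$ in the output size of Theorem~\ref{thm:eh} would improve on it, even when nothing is hidden. For Theorem~\ref{thm:main} we leave open the gap between $\frac12$ and the exponent $\frac34$ of~\cite{KP06}. We also leave open whether our ratio can be achieved deterministically. Randomness is used only to keep the lists in Theorem~\ref{thm:sift} short.

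\section{Sifting}\label{sec:sifting}

In this section we prove Theorem~\ref{thm:sift}. Write $m=|U|$ and fix
\[
\rho=\frac1{2h^3},\qquad \Lambda=1+\frac{\rho}{200},\qquad \epsilon=\frac{\rho}{800h},\qquad \lambda=1+\epsilon,\qquad K=\frac1\delta .
\]
Let $d$ be the least odd integer with $d\ge\log(2h/\delta)$, and let $\beta=\rho^d/(2h)$. These parameters define the set $\cK$ and the notion of spreadness from Section~\ref{sec:tensors}. They satisfy
\[
\lambda^{2h}\le\Lambda,\qquad d\ge3,\qquad \rho\le\tfrac1{16},\qquad \beta\Lambda^d\le\tfrac12,\qquad \beta\ge\delta^{O(1)}.
\]

\begin{lemma}[Spread Tensors Rarely Vanish]\label{lem:spread}
Let $M\in\cK$ be spread, and let $U_0=\{v\in U: M_1(v)\ge1-\rho\}$. Then $|U_0|\ge0.99m$ and $|\cF\cap U_0^h|\le\delta m^h$.
\end{lemma}

\begin{proof}
We first bound the upper tails. Fix $i\ge1$ and a tuple $v\in U^j$. Suppose that for every $t\le j$ the prefix $(v_1,\dots,v_t)$ lies outside $\Omega_{t,i}(M)$. Since $M_0=1$, induction on $t$ gives $M_j(v)\le\lambda^{2ij}\le\Lambda^i$. By a union bound,
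\begin{equation}\label{eq:tail}
\Pr_{v\in U^j}\bigl[M_j(v)>\Lambda^i\bigr]\le h\beta^i\qquad\text{for all $j\in[h]$ and $i\ge1$.}
\end{equation}

\paragraph{Size of $U_0$.}
By~\eqref{eq:tail},
\[
\Ex(M_1-\Lambda)_+\le\sum_{i\ge1}\Lambda^{i+1}h\beta^i\le2h\beta\Lambda^2=\rho^d\Lambda^2\le\frac{\rho}{200}.
\]
As $\Ex M_1=1$, we get $\Ex(\Lambda-M_1)_+=\Lambda-1+\Ex(M_1-\Lambda)_+\le\rho/100$. Every vertex outside $U_0$ has $\Lambda-M_1>\rho$. So at most $m/100$ vertices lie outside $U_0$.

\paragraph{Lower Tails.}
For $j=1,2,4,\dots,h$ let $\rho_j=j^3\rho\le\frac12$ and
\[
G_j=\{u\in U_0^j: M_j(u)\ge1-\rho_j\}.
\]
We prove by induction that
\begin{equation}\label{eq:good}
|U_0^j\setminus G_j|\le(j-1)\,2^{1-d}\,m^j.
\end{equation}
For $j=1$ this is the definition of $U_0$. Assume~\eqref{eq:good} for some $j\le h/2$, and define a matrix on $U^j\times U^j$ by
\[
N(u,u')=M_{2j}(u,u')-M_j(u)M_j(u').
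\]
The form $\mathsf B(g,g')=\Ex[M_{2j}(u,u')g(u)g'(u')]$ is positive semidefinite and has $\mathsf B(1,1)=1$. The quadratic form of $N$ is $\mathsf B(g,g)-\mathsf B(g,1)^2$, which is nonnegative by Cauchy--Schwarz. So $N$ is positive semidefinite, and by the Schur product theorem so is its entrywise power $N^d$. Let $\chi$ be the indicator of $G_j\times G_j$. Then $\Ex[\chi N^d]\ge0$, and because $d$ is odd,
\begin{equation}\label{eq:odd}
\Ex[\chi N_-^d]\le\Ex[\chi N_+^d].
\end{equation}

On $G_j\times G_j$ we have $M_j(u)M_j(u')\ge1-2\rho_j$. There, $M_{2j}\le\Lambda$ implies $N\le3\rho_j$, and $\Lambda^i<M_{2j}\le\Lambda^{i+1}$ implies $N\le\Lambda^{i+1}$. Hence, by~\eqref{eq:tail},
\[
\Ex[\chi N_+^d]\le(3\rho_j)^d+\sum_{i\ge1}h\beta^i\Lambda^{(i+1)d}
\le(3\rho_j)^d+2h\beta\Lambda^{2d}=(3\rho_j)^d+(\rho\Lambda^2)^d\le2(3\rho_j)^d.
\]
By~\eqref{eq:odd} and Markov's inequality, at most $2^{1-d}m^{2j}$ pairs in $G_j\times G_j$ have $N<-6\rho_j$. Every other pair in $G_j\times G_j$ has $M_{2j}\ge1-8\rho_j=1-\rho_{2j}$, and so belongs to $G_{2j}$. Therefore
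\[
|U_0^{2j}\setminus G_{2j}|\le\bigl(2(j-1)+1\bigr)2^{1-d}m^{2j},
\]
which is~\eqref{eq:good} for $2j$.

Finally, $M\ge1-\rho_h=\frac12$ on $G_h$, whereas $M=0$ on $\cF$. Thus $|\cF\cap U_0^h|\le(h-1)2^{1-d}m^h\le\delta m^h$.
\end{proof}

\begin{algorithm}[t]
\caption{The algorithm of Theorem~\ref{thm:sift}.}\label{alg:sift}
\begin{algorithmic}[1]
\Procedure{Sift}{$U,\cF,\delta$}
\If{$\cK=\emptyset$} \Return empty lists \EndIf
\State Choose $M\in\cK$, set $\Sigma\gets0$, and set $\cL_i\gets\emptyset$ for all $i$
\While{$\Sigma\le\Gamma$}
  \If{$M$ is spread} \Return $\{v\in U:M_1(v)\ge1-\rho\}$ \EndIf
  \State Choose $j,i$ with $|\Omega_{j,i}(M)|>\beta^im^j$
  \State Obtain $\Omega$ from $\Omega_{j,i}(M)$ by deleting all sections of size less than $\beta^im/2$
  \State Sample $s$ independent uniform elements $(w,v)\in\Omega$ and add each $\Omega_w$ to $\cL_i$\label{line:sample}
  \State $M\gets$ the projection of $M-\frac{\epsilon}{8\lambda^i}F$ onto $\cK$, with $F$ as in~\eqref{eq:test}
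  \State $\Sigma\gets\Sigma+|\Omega|/m^j$
\EndWhile
\State\Return $\cL_1,\cL_2,\dots$
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:sift}]
For $\Omega\subseteq U^{j-1}\times U$ and $w\in U^{j-1}$, call $\Omega_w=\{v:(w,v)\in\Omega\}$ a \emph{section} of $\Omega$. Set
\[
\Gamma=64K^h/\epsilon^2,\qquad s=\lceil2K^h\epsilon^{-1}\ln(1/\delta)\rceil.
\]
The procedure is Algorithm~\ref{alg:sift}. The test function $F\colon U^h\to\mathbb R$ used there depends only on the first $j$ coordinates $(w,v)$, and is given by
\begin{equation}\label{eq:test}
F(w,v)=\one_\Omega(w,v)-\lambda^i\,\frac{|\Omega_w|}{m}.
\end{equation}
All choices outside Line~\ref{line:sample} are made deterministically, so the sequence of tensors $M$ depends only on the input. In each iteration write $\omega=|\Omega|/m^j$. Deleting the small sections removes at most $\beta^im^j/2$ tuples, so $\omega\ge\beta^i/2$.

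\paragraph{Correctness of Case~1.}
This is Lemma~\ref{lem:spread}.

\paragraph{Sizes in Case~2.}
Every set in $\cL_i$ has at least $\beta^im/2$ elements. At all times $\Sigma\le\Gamma+1$, so at most $2(\Gamma+1)\beta^{-i}$ iterations have level $i$. Thus $|\cL_i|\le2s(\Gamma+1)\beta^{-i}$. Since $s$, $\Gamma$ and $1/\beta$ are all $\delta^{-O(1)}$, both bounds in the theorem hold for a suitable $C_0$.

\paragraph{Correctness of Case~2.}
Let $S$ be $\cF$-free with $\dens_U(S)\ge\delta$. Put $\varphi=\one_S/\dens_U(S)$ and $M^*=\varphi^{\otimes h}$. Then $0\le\varphi\le K$ and $M^*\in\cK$, so $\cK$ is nonempty. In a given iteration, call $w$ \emph{useful} if $\Omega_w\ne\emptyset$ and $\dens_{\Omega_w}(S)\ge\lambda^i\dens_U(S)$. Let $\pi$ be the fraction of tuples $(w,v)\in\Omega$ for which $w$ is useful.

If some iteration has $\pi>\epsilon/(2K^h)$, then its $s$ samples miss the useful sections with probability at most $(1-\pi)^s\le\delta$, and we are done. Suppose for contradiction that $\pi\le\epsilon/(2K^h)$ in every iteration.

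For any tensor $M'$, the definition of the marginals gives
\[
\langle F,M'\rangle=\Ex_{(w,v)\in U^j}\Bigl[\one_\Omega(w,v)\bigl(M'_j(w,v)-\lambda^iM'_{j-1}(w)\bigr)\Bigr].
\]
On $\Omega$ we have $M_j-\lambda^iM_{j-1}\ge(\lambda^{2i}-\lambda^i)\max(M_{j-1},1)\ge\epsilon\lambda^i$. Hence
\[
\langle F,M\rangle\ge\epsilon\lambda^i\omega.
\]
For the true tensor, with empty sections contributing zero,
\[
\langle F,M^*\rangle=\Ex_{w\in U^{j-1}}\biggl[\varphi^{\otimes(j-1)}(w)\cdot\frac{|\Omega_w|}{m}\cdot\Bigl(\frac{\dens_{\Omega_w}(S)}{\dens_U(S)}-\lambda^i\Bigr)\biggr]\le K^h\pi\omega\le\frac{\epsilon\omega}{2},
\]
because only useful $w$ contribute positive terms. So $\langle F,M-M^*\rangle\ge\epsilon\lambda^i\omega/2$. Moreover $\Ex_w(|\Omega_w|/m)^2\le\omega$, and therefore $\|F\|\le2\lambda^i\sqrt\omega$. It follows that
\[
\Bigl\|M-\frac{\epsilon}{8\lambda^i}F-M^*\Bigr\|^2\le\|M-M^*\|^2-\frac{\epsilon^2\omega}{8}+\frac{\epsilon^2\omega}{16}=\|M-M^*\|^2-\frac{\epsilon^2\omega}{16}.
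\]
Projecting onto the convex set $\cK$ does not increase the distance to $M^*\in\cK$.

All tensors in $\cK$ are nonnegative, have mean $1$ and are at most $K^h$. So initially $\|M-M^*\|^2\le\|M\|^2+\|M^*\|^2\le2K^h$. Summing over the iterations gives $\Sigma\le32K^h/\epsilon^2<\Gamma$ at the end. But the loop ends in Case~2 only when $\Sigma>\Gamma$, a contradiction.

\paragraph{Running Time.}
Each iteration has $\omega\ge m^{-h}$, so there are at most $(\Gamma+1)m^h$ iterations. The set $\Omega_{j,i}(M)$ is empty once $\lambda^{2i}\ge K^h$, so only $O(\log K)$ levels have to be inspected. Each iteration thus takes time $\poly(m,1/\delta)$, including the projection.
\end{proof}

\section{Pure Pairs and Cographs}

We now prove Theorem~\ref{thm:split} and then Theorem~\ref{thm:eh}.

\subsection{Splitting}

The following lemma is a counting form of the embedding argument of~\cite{EH89}. We include the proof because we need an algorithm and sides of equal size.

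\begin{lemma}[Finding a Pure Pair]\label{lem:pair}
For every $H$ there is a constant $C_1\ge1$ such that the following holds for all $\eta\in(0,\frac12]$. Let $R$ be a set of $r\ge\eta^{-C_1}$ vertices that contains at most $\eta^{C_1}r^h$ copies of $H$. Then in time $\poly(r)$ we can find an $\eta$-pure pair $(A,B)$ in $R$ with $|A|=|B|\ge\eta^{C_1}r$. If $H$ is complete, the pair is $\eta$-sparse.
\end{lemma}

\begin{proof}
Let $\theta=\eta/2$ and $x=\theta^{h-1}\lfloor r/h\rfloor$. Start with disjoint candidate sets $X_1,\dots,X_h\subseteq R$ of size $\lfloor r/h\rfloor$, and explore partial embeddings of $H$ as follows.

In step $t<h$, for $v\in X_t$ and $l>t$, let $X_l(v)$ be the set of neighbors of $v$ in $X_l$ if $tl\in E(H)$, and the set of its non-neighbors in $X_l$ otherwise. Call $v$ \emph{bad for $l$} if $|X_l(v)|<\theta|X_l|$. If, for some $l$, at least $|X_t|/(2h)$ vertices are bad for $l$, we stop and let $A_0$ be the set of these vertices and $B_0=X_l$. Otherwise at least half of the vertices $v\in X_t$ are bad for no $l$. We branch on each of them, and go on to step $t+1$ with the candidate sets $X_l(v)$. The search takes time $r^{O(h)}$, and all candidate sets have size at least $x$.

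If the search never stops, it exhibits at least $(x/2)^h$ copies of $H$. This exceeds $\eta^{C_1}r^h$ when $C_1$ is large enough. So it stops with a $\theta$-pure pair $(A_0,B_0)$, where $|A_0|\ge x/(2h)$ and $|B_0|\ge x$. The pair is sparse if $tl\in E(H)$.

It remains to equalize the sides. Let $q=\lfloor x/(4h)\rfloor$, which is at least $\eta^{C_1}r$ for large enough $C_1$. Take any $A_1\subseteq A_0$ of size $2q$. Let $B$ consist of the $q$ vertices of $B_0$ that are exceptional for the fewest vertices of $A_1$. There are then at most $2\theta q^2$ exceptional pairs between $A_1$ and $B$. Hence at least $q$ vertices of $A_1$ have at most $2\theta q=\eta|B|$ exceptional partners in $B$. Let $A$ consist of $q$ such vertices.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Let $m=|U|$ and $\delta=\eta^{C_1}/100^h$, and take $\lambda$ from Theorem~\ref{thm:sift}. Note that $\delta\le\eta$. We choose $C$ large enough that $m\ge1/\delta$. Call $\Sift(U,\cF,\delta)$, where $\cF$ is the set of copies of $H$ in $U$. If it returns lists, we return these lists together with $\cP=\emptyset$. Outcome~2 then holds with probability at least $1-\delta$, by Theorem~\ref{thm:sift} applied to $S\cap U$.

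Suppose that it returns a set $U_0$. Start with $R=U_0$. As long as $|R|\ge m/100$, the set $R$ has at least $\eta^{-C_1}$ vertices and at most $\delta m^h\le\eta^{C_1}|R|^h$ copies of $H$. We apply Lemma~\ref{lem:pair}, add the resulting pair to $\cP$, and remove both of its sides from $R$. In the end the pairs are disjoint, and they cover all but at most $m/50$ vertices of $U$. Let $R^+\subseteq U$ be a set of $\lceil m/50\rceil\le0.03m$ vertices that contains the uncovered ones. We let $\cL_1$ consist of $R^+$ and all sides of all pairs, and leave the other lists empty.

\paragraph{Sizes and Running Time.}
All sides and $R^+$ have size at least $\delta m$, so $\cP$ and $\cL_1$ have at most $1/\delta+1$ members. Since $\delta\ge\eta^{O(1)}$, the size bounds hold in both cases for a suitable $C$. The running time is $\poly(m)$ because $1/\delta\le m$.

\paragraph{Correctness.}
Suppose that $\Sift$ returned $U_0$ and that neither outcome holds. As $\lambda\le\frac32$, the density of $S$ is below $\frac32\alpha$ in $R^+$ and in every side. It is also below $\frac14\alpha$ in at least one side of each pair. The two sides of a pair have equal size, so
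\[
\alpha m=|S\cap U|\le\sum_{(A,B)\in\cP}|A|\Bigl(\frac{\alpha}{4}+\frac{3\alpha}{2}\Bigr)+\frac{3\alpha}{2}|R^+|\le(0.875+0.045)\,\alpha m.
\]
This is a contradiction.
\end{proof}

\subsection{Growing a Cograph}

\begin{algorithm}[t]
\caption{The recursion behind Theorem~\ref{thm:eh}.}\label{alg:find}
\begin{algorithmic}[1]
\Procedure{Find}{$U,\ell,a$}
\If{$\ell=0$} \Return a single vertex of $U$ \EndIf
\If{$|U|<\eta^{-C}$} \Return ``fail'' \EndIf
\State Compute $\cP,\cL_1,\cL_2,\dots$ by $\Split(U,\eta)$
\For{each $i\in[a]$ and $W\in\cL_i$}
  \If{$\Find(W,\ell,a-i)$ returns a set $T$} \Return $T$ \EndIf
\EndFor
\For{each $(A,B)\in\cP$}
  \If{$\Find(A,\ell-1,a+b)$ returns a set $T_A$}
    \State Obtain $B'$ from $B$ by deleting all exceptional partners of vertices in $T_A$
    \If{$\Find(B',\ell-1,a+b)$ returns a set $T_B$} \Return $T_A\cup T_B$ \EndIf
  \EndIf
\EndFor
\State\Return ``fail''
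\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:eh}]
Take $\lambda$ and $C$ from Theorem~\ref{thm:split}, and let $b=\lceil\log_\lambda8\rceil$. For a constant $c>0$ that we fix below, put
\[
k=2^{c\sqrt{\log n}},\qquad L=\lceil2\log k\rceil,\qquad a_0=\lceil\log_\lambda k\rceil,\qquad t_0=a_0+(b+1)L,
\]
and
\[
\eta=\frac{\lambda^{-t_0}}{8\cdot2^L\,t_0},\qquad Q=2\eta^{-C}.
\]
Then $t_0=O(c\sqrt{\log n}+1)$ and $\log Q=O(t_0)$, with constants that do not depend on $c$. We can therefore choose $c$ so small that $n\ge Q^{t_0+1}$ for all large $n$.

We run $\Find(V(G),L,a_0)$; see Algorithm~\ref{alg:find}. A call $\Find(U,\ell,a)$ looks for a cograph on $2^\ell$ vertices of $U$, on the assumption that the hidden set has density at least $\lambda^{-a}$ in $U$. Define its \emph{budget} as $t=a+(b+1)\ell$. A recursive call on a set in $\cL_i$ has budget $t-i$, and a recursive call on a side of a pair has budget $t-1$. In particular, $a\le t\le t_0$ and $\ell\le L$ in every call.

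\paragraph{Correctness of the Output.}
By the choice of $B'$, there are no edges between $T_A$ and $T_B$ if $(A,B)$ is sparse, and all edges are present if it is dense. By induction, every returned set has $2^\ell$ vertices and induces a cograph. If $H$ is complete, then all pairs are sparse and the set is independent. If the top call succeeds, its cograph has $2^L\ge k^2$ vertices, and we extract a clique or an independent set of size at least $k$.

\paragraph{Success Probability.}
Fix an $H$-free set $S$ of at least $n/k$ vertices.

\begin{claim}
A call $\Find(U,\ell,a)$ with budget $t$ fails with probability at most $\eta\,t\,2^\ell$, provided that $|U|\ge Q^{t+1}$ and $\dens_U(S)\ge\lambda^{-a}$.
\end{claim}

\begin{proof}
We use induction on $t$. A call with $\ell=0$ does not fail, so let $\ell\ge1$. We have $|U|\ge\eta^{-C}$ and
\begin{equation}\label{eq:density}
\dens_U(S)\ge\lambda^{-a}\ge\lambda^{-t_0}\ge8\cdot2^L\eta.
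\end{equation}
So Theorem~\ref{thm:split} applies, and except with probability $\eta$ one of its two outcomes holds. The recursive calls use fresh randomness.

In outcome~2, some $W\in\cL_i$ has $\dens_W(S)\ge\lambda^{i-a}$, which forces $i\le a$. Also $|W|\ge Q^{-i}|U|\ge Q^{t-i+1}$. By induction, the call on $W$ fails with probability at most $\eta(t-1)2^\ell$.

In outcome~1, some pair $(A,B)$ has density at least $\lambda^{-a}/4$ on both sides. The set $A$ has density at least $\lambda^{-a-b}$ and size at least $Q^t$, so the hypotheses of the claim hold for the call on $A$. Whichever set $T_A$ that call returns, we delete at most $2^L\eta|B|$ vertices from $B$. By~\eqref{eq:density} this is at most $\lambda^{-a}|B|/8$. Hence
\[
\dens_{B'}(S)\ge\frac{\lambda^{-a}}{4}-\frac{\lambda^{-a}}{8}\ge\lambda^{-a-b}
\qquad\text{and}\qquad
|B'|\ge\frac{|B|}{2}\ge\frac{|U|}{Q}\ge Q^t.
\]
So the hypotheses also hold for the call on $B'$. By induction, one of the two calls fails with probability at most $2\cdot\eta(t-1)2^{\ell-1}$.

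In both outcomes, the total failure probability is at most $\eta+\eta(t-1)2^\ell\le\eta\,t\,2^\ell$.
\end{proof}

The top call satisfies the hypotheses of the claim, so it fails with probability at most $\eta\,t_0\,2^L\le\frac18$. Repeating it $O(\log n)$ times gives success with high probability.

\paragraph{Running Time.}
Let $Z(t)$ bound the total number of calls caused by a call with budget $t$. Then $Z(0)=1$ and
\[
Z(t)\le1+\sum_{i=1}^tQ^i\,Z(t-i)+2Q\,Z(t-1).
\]
By induction $Z(t)\le(6Q)^t$, because $\sum_{i\ge1}6^{-i}+\frac26=\frac8{15}$. As $Q\ge2$, the total number of calls is at most $(6Q)^{t_0}\le Q^{4t_0}\le n^4$. Apart from its recursive calls, each call takes polynomial time.
\end{proof}

\section{Maximum $\Pi$-Subgraph and Minimum $\Pi$-Partition}

It remains to derive the approximation algorithms. Let $\Pi$ be nontrivial and hereditary. By Ramsey's theorem, $\Pi$ contains all complete graphs or all edgeless graphs. Complementing both the input and the property if necessary, we may assume that it contains all edgeless graphs.

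If $\Pi$ also contains all complete graphs, let $H$ be any graph outside $\Pi$. Otherwise let $H$ be a complete graph outside $\Pi$. In both cases every graph in $\Pi$ is $H$-free, and every set returned by the algorithm of Theorem~\ref{thm:eh} induces a graph in $\Pi$.

Let $c$ be the constant of Theorem~\ref{thm:eh}, and put
\[
\kappa=2^{(c/4)\sqrt{\log n}}.
\]
We may assume that $n$ is large. For $n'\ge\sqrt n$ we then have $2^{c\sqrt{\log n'}}\ge\kappa^2\ge2\kappa$. Theorem~\ref{thm:eh} therefore gives the following statement.

\begin{quote}
$(\ast)$ Let $V'$ be a set of at least $\sqrt n$ vertices, and suppose that some subset of density at least $1/(2\kappa)$ in $V'$ induces a graph in $\Pi$. Then with high probability we find at least $\kappa^2$ vertices of $V'$ that induce a graph in $\Pi$.
\end{quote}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $w$ be the largest vertex weight, and let $V'$ be the set of vertices of weight at least $w/(2\kappa)$. We run the algorithm of $(\ast)$ on $V'$. We return the heavier of its output, if there is one, and a single vertex of weight $w$.

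If the optimum is at most $nw/\kappa$, the single vertex achieves the ratio $n/\kappa$. Otherwise, the vertices outside $V'$ contribute at most $nw/(2\kappa)$ to an optimal solution. That solution then has at least $n/(2\kappa)\ge\sqrt n$ vertices in $V'$, and these induce a graph in $\Pi$. By $(\ast)$, with high probability we find a solution of weight at least $\kappa^2\cdot w/(2\kappa)=\kappa w/2$. The optimum is at most $nw$, so the ratio is at most $2n/\kappa=n/2^{\Omega(\sqrt{\log n})}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:partition}]
While at least $\sqrt n$ vertices remain, we run the algorithm of $(\ast)$ on them. If it returns at least $\kappa^2$ vertices, we remove them as one part; otherwise we stop. The vertices left at the end become singleton parts.

We never use more than $n$ parts, so the ratio is at most $n/\kappa$ if the optimum exceeds $\kappa$. If the optimum is at most $\kappa$, then every vertex set has a subset of density at least $1/\kappa$ that induces a graph in $\Pi$. With high probability every invocation of $(\ast)$ then succeeds, and we use at most $n/\kappa^2+\sqrt n\le n/\kappa$ parts.
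\end{proof}

\begin{thebibliography}{99}

\bibitem{AFKLM24}
A.~Abboud, N.~Fischer, Z.~Kelley, S.~Lovett and R.~Meka.
New graph decompositions and combinatorial Boolean matrix multiplication algorithms.
In \emph{STOC}, 2024.

\bibitem{AK98}
N.~Alon and N.~Kahale.
Approximating the independence number via the $\vartheta$-function.
\emph{Mathematical Programming}, 80, 1998.

\bibitem{BRS11}
B.~Barak, P.~Raghavendra and D.~Steurer.
Rounding semidefinite programming hierarchies via global correlation.
In \emph{FOCS}, 2011.

\bibitem{BH92}
R.~Boppana and M.~M. Halld\'orsson.
Approximating maximum independent sets by excluding subgraphs.
\emph{BIT}, 32, 1992.

\bibitem{BNSS24}
M.~Buci\'c, T.~Nguyen, A.~Scott and P.~Seymour.
Induced subgraph density. I. A loglog step towards Erd\H{o}s--Hajnal.
\emph{International Mathematics Research Notices}, 2024.

\bibitem{CFLP00}
R.~D. Carr, L.~K. Fleischer, V.~J. Leung and C.~A. Phillips.
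Strengthening integrality gaps for capacitated network design and covering problems.
In \emph{SODA}, 2000.

\bibitem{CS08}
E.~Chlamt\'a\v{c} and G.~Singh.
Improved approximation guarantees through higher levels of SDP hierarchies.
In \emph{APPROX}, 2008.

\bibitem{EH89}
P.~Erd\H{o}s and A.~Hajnal.
Ramsey-type theorems.
\emph{Discrete Applied Mathematics}, 25, 1989.

\bibitem{Fei04}
U.~Feige.
Approximating maximum clique by removing subgraphs.
\emph{SIAM Journal on Discrete Mathematics}, 18, 2004.

\bibitem{FK05}
U.~Feige and S.~Kogan.
The hardness of approximating hereditary properties.
Manuscript, 2005.

\bibitem{FS08}
J.~Fox and B.~Sudakov.
Induced Ramsey-type theorems.
\emph{Advances in Mathematics}, 219, 2008.

\bibitem{GLS88}
M.~Gr\"otschel, L.~Lov\'asz and A.~Schrijver.
\emph{Geometric Algorithms and Combinatorial Optimization}.
Springer, 1988.

\bibitem{GS12}
V.~Guruswami and A.~K. Sinop.
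Faster SDP hierarchy solvers for local rounding algorithms.
In \emph{FOCS}, 2012.

\bibitem{Hal00}
M.~M. Halld\'orsson.
Approximations of weighted independent set and hereditary subset problems.
\emph{Journal of Graph Algorithms and Applications}, 4, 2000.

\bibitem{KLM24}
Z.~Kelley, S.~Lovett and R.~Meka.
Explicit separations between randomized and deterministic number-on-forehead communication.
In \emph{STOC}, 2024.

\bibitem{KM23}
Z.~Kelley and R.~Meka.
Strong bounds for 3-progressions.
In \emph{FOCS}, 2023.

\bibitem{KP06}
S.~Khot and A.~K. Ponnuswami.
Better inapproximability results for MaxClique, Chromatic Number and Min-3Lin-Deletion.
In \emph{ICALP}, 2006.

\bibitem{LY80}
J.~M. Lewis and M.~Yannakakis.
The node-deletion problem for hereditary properties is NP-complete.
\emph{Journal of Computer and System Sciences}, 20, 1980.

\bibitem{LY93}
C.~Lund and M.~Yannakakis.
The approximation of maximum subgraph problems.
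In \emph{ICALP}, 1993.

\bibitem{Man26}
P.~Manurangsi.
Improved approximation algorithm for maximum balanced biclique.
arXiv:2604.27141, 2026.

\bibitem{Zin03}
M.~Zinkevich.
Online convex programming and generalized infinitesimal gradient ascent.
In \emph{ICML}, 2003.

\end{thebibliography}

\end{document}
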